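\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\del}{\partial}
\newcommand{\sm}{\setminus}
\newcommand{\ep}{\varepsilon}
\newcommand{\CF}{\mathit{CF}}
\newcommand{\HFL}{\widehat{\mathit{HFL}}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\tb}{\operatorname{tb}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\fr}{\operatorname{fr}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\coNP}{\mathrm{coNP}}

\begin{document}

\title[The complexity of tau and the four-ball genus]{Grid diagrams and the complexity of the tau-invariant and the four-ball genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{57K18, 57K10, 68Q17}


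\begin{abstract}
We use grid diagrams to show that it is both $\NP$-hard and $\coNP$-hard to decide whether the Ozsv\'{a}th-Szab\'{o} invariant $\tau$ of a knot vanishes. The same construction shows that computing the smooth four-ball genus of a knot in $S^3$ is $\NP$-hard, even approximately.
\end{abstract}

\maketitle

\section{Introduction}

Knot invariants differ widely in how hard they are to compute from a diagram. The Alexander polynomial and the signature can be found in polynomial time, while the Jones polynomial is $\#\mathrm{P}$-hard \cite{JVW}. Upper bounds on the Seifert genus can be certified in polynomial time \cite{AHT}, and so can lower bounds \cite{LacNorm}; hence the Seifert genus is not $\NP$-hard unless $\NP=\coNP$. A number of problems about links are known to be $\NP$-hard \cite{LacHard, KT, MRST}. The closest to our subject is the theorem of de Mesmay, Rieck, Sedgwick and Tancer \cite{MRST} that the four-ball Euler characteristic of a link is $\NP$-hard to compute. Their reduction needs links with many components. As far as we know, the corresponding problem for the four-ball genus of a knot has remained open.

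One of the most useful lower bounds for the four-ball genus is the concordance invariant $\tau$ of \cite{OSfour, Ras}. It can be computed from a grid diagram of index $n$ by means of a chain complex with $n!$ generators \cite{MOS}, and there are algorithms which perform much better in practice \cite{OSbordered}. Since $\tau$ is only one integer extracted from that complex, one might hope that it can be computed in polynomial time, as the signature can.

We will show that this is impossible unless $\mathrm{P}=\NP$. Deciding whether $\tau(K)=0$ is both $\NP$-hard and $\coNP$-hard, even for knots of genus at most one with trivial Alexander polynomial (Theorem~\ref{thm:tau}). We will also show that the smooth four-ball genus of a knot is $\NP$-hard (Theorem~\ref{thm:genus}). For every $\delta>0$, both invariants remain $\NP$-hard if we allow an additive error of $c^{1-\delta}$, where $c$ is the number of crossings in the input (Theorem~\ref{thm:approx}).

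The main idea is taken from Sarkar's combinatorial proof of the Milnor conjecture \cite{Sar}. There the chain complex is built from the $O$-markings alone, and the $X$-markings only put a filtration on it, so that a saddle can be realised by the identity map. We will use this to compare a link with all of its sublinks on a single complex. When $\tau$ is as large as a Seifert surface allows, the comparison produces one integer vector which satisfies a Bennequin-type inequality for every sublink at once. We will construct links for which such a vector encodes a satisfying assignment of a given Boolean formula. In the other direction, a satisfying assignment will produce a Legendrian representative, and hence an efficient cobordism to a torus knot. That step follows the arguments of Rudolph \cite{RudQP, RudTB}, which were applied to $\tau$ in \cite{Liv, Pla}.

\section{Knot cobordisms and fronts}

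All knots and links are oriented and lie in $S^3$, and all surfaces are smooth and oriented. We write $-L$ for the reverse of a link $L$, $\overline{K}$ for the reversed mirror image of a knot $K$, $g(K)$ for its Seifert genus, and $g^*(K)$ for its four-ball genus. A \emph{saddle} is an oriented band move. A \emph{ribbon presentation} of a link is a way of obtaining it from a $u$-component unlink by $s$ saddles, and its \emph{Euler characteristic} is $\chi=u-s$.

The invariant $\tau$ is an integer, it is additive under connected sum, and it satisfies $\tau(\overline{K})=-\tau(K)$ \cite{OSfour}. We will also use the following.

\begin{thm}\cite{OSfour, Sar}\label{thm:cobordism}
If two knots are joined by a connected cobordism of genus $g$, then their $\tau$-invariants differ by at most $g$. For a positive torus knot $T=T(p,q)$, we have $\tau(T)=g(T)=\frac{(p-1)(q-1)}{2}$.
\end{thm}

A \emph{formula} will mean a Boolean formula in conjunctive normal form, in which each clause involves exactly three distinct variables, and each variable occurs in some clause. Satisfiability of such formulas is $\NP$-complete \cite{GJ}. Our main theorem is the following reduction.

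\begin{thm}\label{thm:main}
There is a polynomial-time algorithm which takes a formula $\varphi$, and returns a positive integer $m$ and diagrams of a knot $K$ and of a positive torus knot $T$, with the following properties.
\begin{enumerate}
\item If $\varphi$ is satisfiable, then $\tau(K)=m$, and there is a connected cobordism of genus $g(T)-m$ from $K$ to $T$.
\item If $\varphi$ is not satisfiable, then $\tau(K)\leq m-1$.
\end{enumerate}
\end{thm}

We will describe $K$ using fronts of Legendrian links, for which we refer to \cite{Etn}. At a crossing of a front, the strand of smaller slope is on top. The number $\tb$ is the writhe minus half the number of cusps, and $2\rot$ is the number of downward cusps minus the number of upward cusps. Adding a \emph{zigzag} to a component lowers its $\tb$ by one, and does not change the smooth link. A small vertical translate of a front is a push-off in which each component has framing equal to its $\tb$. We will need three standard constructions.

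\subsubsection*{Closed braids}
Take $k$ small vertical translates of the two-cusped front of the unknot. Each component has $\tb=-1$, and the link is the closure of the negative full twist $\Delta^{-2}$. The upper branches are $k$ parallel strands, which we orient from left to right. Inserting there a front for a braid $\beta$ gives the closure of $\beta\Delta^{-2}$.

\subsubsection*{Negative crossings}
An ordinary crossing between two such strands is positive. Suppose instead that one strand is to descend across several adjacent strands while passing underneath them, so that all the crossings are negative. There are two ways to draw this, cf.\ \cite{EH}. The descending strand can make a single downward zigzag, and cross all the others along the middle, backward, part of that zigzag. Alternatively, each of the other strands can in turn make an upward zigzag, and cross the descending strand along the middle part of its own zigzag. The two tangles are smoothly isotopic relative to their endpoints. In either case, we say that the strands which make the zigzags \emph{pay} for the crossings.

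\subsubsection*{Merges}
Choose points on two different components, one point to the left of the other. By Legendrian Reidemeister I moves, create a right cusp near the first point and a left cusp near the second, one of them upward and the other downward. By Reidemeister II moves, pull the first cusp along a path running from left to right until it faces the second. Then replace the two facing cusps by two parallel strands. This is a saddle which joins the two components. It raises the $\tb$ of the whole front by one, and preserves its $\rot$.

\begin{lem}\label{lem:torus}
There is a constant $\kappa$ with the following property. Suppose that a knot $K$ has a front with at most $N$ crossings and cusps, with $\tb=2m-1$ and $\rot=0$. Let $n\geq\kappa N$ and $T=T(n,n^2+1)$. Then there is a connected cobordism of genus $g(T)-m$ from $K$ to $T$. In particular, $\tau(K)\geq m$.
\end{lem}

\begin{proof}
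The front can be converted to a grid diagram of index $O(N)$. This in turn gives a braid with closure $K$, with $O(N)$ strands and $O(N^2)$ letters, whose writhe minus its number of strands is $\tb-\rot$ \cite{KN}. If $\kappa$ is large enough, positive stabilisations produce a braid with exactly $n$ strands, at most $n^2$ letters, and writhe $2m-1+n$.

Inserting a positive letter into a braid word is a saddle. By such insertions, we can turn each letter $\sigma_i^{\pm1}$ into $\sigma_1\sigma_2\cdots\sigma_{n-1}$, first cancelling the letter if it is negative. Further insertions give $(\sigma_1\cdots\sigma_{n-1})^{n^2+1}$, whose writhe is $2g(T)+n-1$. Each saddle raises the writhe by one, so we have used $2(g(T)-m)$ saddles. The last assertion follows from Theorem~\ref{thm:cobordism}.
\end{proof}

\section{Grid diagrams}

We follow the conventions of \cite{Sar}, and we work over $\F_2$. More details can be found in \cite{MOST, OSS}.

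\subsection{The complex and its filtrations}
An $S^3$-grid diagram of index $n$ is an $n\times n$ toroidal grid with one $O$-marking in each row and in each column. Its generators are the sets of $n$ lattice points with one point on each horizontal circle and one on each vertical circle. Let $\CF$ be the vector space spanned by the generators, with the differential $\del$ that counts empty rectangles containing no $O$-marking. In the language of \cite{Sar}, all the $O$-markings are special. The homology of $\CF$ in Maslov grading zero is $\F_2$ \cite[Theorem 3.1]{Sar}. Call a cycle \emph{essential} if it represents the non-zero class in that grading.

A link-grid diagram $\mf{L}$ has, in addition, one $X$-marking in each row and in each column. It represents the link drawn by going horizontally from $X$ to $O$ and vertically from $O$ to $X$, with the vertical segments on top. A square which contains both markings stands for a small split unknot. Cut the torus open to a square. For two points $p$ and $q$, let $\mc{J}(p,q)$ be $\frac12$ if $(p_1-q_1)(p_2-q_2)>0$ and $0$ otherwise, and extend $\mc{J}$ bilinearly. The Alexander grading of a generator is
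\[
A(x)=\mc{J}\Big(x-\frac{X+O}{2},X-O\Big)-\frac{n-1}{2},
\]
and $\del$ does not increase it. Let $\tau_{\mf{L}}$ be the least $a$ for which there is an essential cycle all of whose terms satisfy $A\leq a$. Note that the $X$-markings affect $A$, but they affect neither $\CF$ nor the set of essential cycles.

If $\mf{L}$ represents a knot $K$, then $\tau_{\mf{L}}=\tau(K)$. Indeed, $\tau(K)$ is defined in the same way from the complex with only one special marking. Up to filtered quasi-isomorphism, $\CF$ is the tensor product of that complex with $n-1$ copies of a vector space with generators in Maslov and Alexander gradings $(0,0)$ and $(-1,-1)$ \cite[Section 14.1]{OSS}, and this does not affect the class in Maslov grading zero. For links, $\tau_{\mf{L}}$ is a renormalisation of the invariant studied in \cite{Cav}.

\begin{lem}\label{lem:sarkar}
The number $\tau_{\mf{L}}$ has the following properties.
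\begin{enumerate}
\item If $\mf{L}$ represents a link with a ribbon presentation of Euler characteristic $\chi$, then $\tau_{\mf{L}}\leq\frac{1-\chi}{2}$.
\item If a knot $K$ is obtained from a link $L$ by $s$ saddles along disjoint bands, then $L$ has a diagram $\mf{L}$, with no square containing two markings, for which $\tau(K)\leq\tau_{\mf{L}}+\frac{s}{2}$.
\end{enumerate}
\end{lem}

\begin{proof}
For the first part, consider the complexes of \cite{Sar} in which exactly one $O$-marking is special, and every other marking $O_i$ carries a variable $U_i$. Their homology is $\F_2$, in Maslov grading zero. By \cite[Sections 3.3 and 3.4, and Lemma 4.1]{Sar}, isotopies, births and saddles induce quasi-isomorphisms between such complexes. These preserve the Maslov grading, and they shift the Alexander filtration by $0$, $-\frac12$ and $\frac12$, respectively. Start with the index-one diagram, whose generator has $A=0$, and follow the ribbon presentation through its $u-1$ births and $s$ saddles. We get a homologically non-trivial cycle for $\mf{L}$, with one of its markings special, in filtration level $\frac{s-u+1}{2}$.

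Now set the variables $U_i$ to zero one at a time. At each stage, $U_i$ acts injectively on the complex and trivially on its homology \cite[Theorem 3.1]{Sar}, so the quotient map is injective on homology. The image of our cycle in $\CF$ is therefore essential.

For the second part, shrink the bands until they are very small. Draw each of them as a $2\times2$ block with $X$-markings in two opposite squares, and complete the picture to a diagram $\mf{L}$ of $L$. Moving the two $X$-markings in a block to its other two squares performs the saddle, leaves $\CF$ unchanged, and raises the Alexander grading of each generator by at most $\frac12$; this is link-grid move $(5)$ of \cite{Sar}. Do this in all $s$ blocks.
\end{proof}

\subsection{Sublinks}
Let $\mf{L}$ represent $L=L_1\cup\dots\cup L_\ell$, and assume that no square contains two markings. Let $X_k$ and $O_k$ now denote the formal sums of the markings on $L_k$, and let $n_k$ be the number of $O$-markings on $L_k$. Set
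\[
A_k(x)=\mc{J}\Big(x-\frac{X+O}{2},X_k-O_k\Big)-\frac{n_k-1}{2},
\]
and $\vec{A}=(A_1,\ldots,A_\ell)$. For a vector $p$, write $|p|=\sum_kp_k$, and write $p\geq q$ if $p_k\geq q_k$ for all $k$. Then $A=|\vec{A}|-\frac{\ell-1}{2}$. A rectangle counted by $\del$ lowers $A_k$ by the number of $X$-markings of $L_k$ that it contains. Let $\CF(p)$ be the span of the generators with $\vec{A}=p$, with the differential that counts empty rectangles containing no markings at all.

We will need two known facts about these gradings. First, by \cite{MOS, MOST}, the homology of $\CF(p)$ is a direct sum of link Floer homology groups $\HFL(L,q)$ with $q\geq p$, and the gradings take values in the affine lattice of \cite{OSlinks}:
\begin{equation}\label{eq:parity}
2A_k(x)\equiv\lk(L_k,L\sm L_k)\pmod 2.
\end{equation}
Second, suppose that $L$ has no split unknotted component and bounds a union of disjoint annuli. Then the Thurston norm of the class of that surface is zero, and \cite[Theorem 1.1]{OSnorm} shows that $\HFL(L,q)=0$ when $2|q|>\ell$. For such links, therefore,
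\begin{equation}\label{eq:vanishing}
H_*(\CF(p))=0\qquad\text{whenever}\qquad |p|>\frac{\ell}{2}.
\end{equation}

The next lemma is a grid version of the familiar fact that link Floer homology remembers sublinks, cf.\ \cite{OSlinks}.

\begin{lem}\label{lem:sublink}
Let $S$ be a non-empty set of components, and suppose that the sublink $L_S$ has a ribbon presentation of Euler characteristic $\chi$. Then there is an essential cycle each of whose terms $x$ satisfies
\[
\sum_{k\in S}\big(2A_k(x)-1\big)\leq-\chi+\lk(L_S,L\sm L_S).
\]
\end{lem}

\begin{proof}
Let $n_S=\sum_{k\in S}n_k$. Keep all the $O$-markings, and keep the $X$-markings of $L_S$. Replace the other $X$-markings by new ones, one in each square that contains an $O$-marking of $L\sm L_S$. The new diagram has the same complex $\CF$, and it represents the split union of $L_S$ with $n-n_S$ unknots. Let $A^S$ be its Alexander grading. By Lemma~\ref{lem:sarkar}, there is an essential cycle whose terms satisfy
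\[
2A^S(x)\leq 1-\chi-(n-n_S).
\]

If a point $q$ lies in no row or column of $L_k$, then $\mc{J}(q,X_k-O_k)$ is the winding number of the projection of $L_k$ around $q$. As we follow a vertical segment of another component $L_j$ from its $O$ to its $X$, this number drops by one at each positive crossing with $L_k$, and rises by one at each negative crossing. Hence $\mc{J}(X_j-O_j,X_k-O_k)=-\lk(L_j,L_k)$ for $j\neq k$. The new $X$-markings form the sum $X-\sum_{j\notin S}(X_j-O_j)$, so bilinearity gives
\[
2A^S(x)=\sum_{k\in S}\big(2A_k(x)-1\big)+n_S-\lk(L_S,L\sm L_S)-(n-1).
\]
Comparing the two displayed formulas proves the lemma.
\end{proof}

The cycle in Lemma~\ref{lem:sublink} depends on $S$. The following lemma will let us impose all of these inequalities on a single vector.

\begin{lem}\label{lem:top}
Suppose that $|\vec{A}|$ takes integer values, and that $H_*(\CF(q))=0$ whenever $|q|>m$. Suppose that some essential cycle has all its terms in $\{|\vec{A}|\leq m\}$, but none has all its terms in $\{|\vec{A}|\leq m-1\}$. Then there is a multi-grading $p$, with $|p|=m$, such that every essential cycle has a term with $\vec{A}\geq p$.
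\end{lem}

\begin{proof}
Fix an essential cycle $z$ with all its terms in $\{|\vec{A}|\leq m\}$. For $|p|=m$, let $z_p$ be the part of $z$ in multi-grading $p$, and let $E_p$ be the quotient complex of $\CF$ spanned by the generators with $\vec{A}\geq p$. The image of $z$ in $E_p$ is $z_p$. Moreover, $\CF(p)$ is a subcomplex of $E_p$, and the quotient has a finite filtration whose graded pieces are complexes $\CF(q)$ with $|q|>m$. These are acyclic, so the inclusion $\CF(p)\hookrightarrow E_p$ is a quasi-isomorphism.

Suppose that the lemma is false. Then for each such $p$, some essential cycle maps to zero in $E_p$. That cycle is homologous to $z$, so $z_p$ is a boundary in $E_p$. Hence $z_p$ is the boundary in $\CF(p)$ of some chain $y_p$ of Maslov grading one. In the full complex, $\del y_p$ is the sum of $z_p$ and of terms with $|\vec{A}|\leq m-1$. Thus $z+\sum_p\del y_p$ is an essential cycle with all its terms in $\{|\vec{A}|\leq m-1\}$, which is a contradiction.
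\end{proof}

\subsection{Doubles of framed links}
Let $\Gamma=\Gamma_1\cup\dots\cup\Gamma_m$ be a framed link. Let $Q$ be its linking matrix, with the framings on the diagonal. Thicken each $\Gamma_i$ to an annulus using its framing. The oriented boundary of these annuli is the \emph{double} $L$ of $\Gamma$. It has $2m$ components $L_i^{\pm}$, where $L_i^{\pm}$ is parallel to $\pm\Gamma_i$. For a non-zero vector $\ep\in\{-1,0,1\}^m$, let $\Gamma^\ep$ be the union of the knots $\ep_i\Gamma_i$ with $\ep_i\neq0$.

\begin{thm}\label{thm:rotation}
Suppose that no row of $Q$ vanishes. Let $\mf{L}$ be a diagram of the double of $\Gamma$ in which no square contains two markings. Then $\tau_{\mf{L}}\leq\frac12$. If equality holds, then there are integers $\rho_1,\ldots,\rho_m$, with $\rho_i\equiv Q_{ii}+1\pmod 2$, such that
\begin{equation}\label{eq:bennequin}
\sum_i\ep_i\rho_i+\ep^{t}Q\ep\leq-\chi
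\end{equation}
for every $\ep$ and every ribbon presentation of $\Gamma^\ep$ of Euler characteristic $\chi$.
\end{thm}

If $\Gamma$ were Legendrian, with $\tb(\Gamma_i)=Q_{ii}$, then its rotation numbers would satisfy \eqref{eq:bennequin} by the slice-Bennequin inequality \cite{RudQP, RudTB}. The theorem finds numbers with the same property without assuming that there is such a representative.

\begin{proof}
An annulus is a disc with one band attached. Therefore the boundary of any collection of the annuli has a ribbon presentation with $\chi=0$, and Lemma~\ref{lem:sarkar} gives $\tau_{\mf{L}}\leq\frac12$.

Assume that equality holds. In the linking number of $L_i^{\pm}$ with the rest of $L$, the contributions of $L_j^+$ and $L_j^-$ cancel for $j\neq i$. Hence
\begin{equation}\label{eq:lk}
\lk(L_i^{\pm},L\sm L_i^{\pm})=-Q_{ii},
\end{equation}
and $|\vec{A}|$ takes integer values by \eqref{eq:parity}. Since no row of $Q$ vanishes, no component of $L$ is split off, so \eqref{eq:vanishing} holds with $\ell=2m$. Finally, $A=\frac12$ is equivalent to $|\vec{A}|=m$. Thus Lemma~\ref{lem:top} applies, and gives a vector $p$. Put $q_i^{\pm}=2p_i^{\pm}-1$, so that $\sum_i(q_i^++q_i^-)=0$. Each cycle supplied by Lemma~\ref{lem:sublink} has a term with $\vec{A}\geq p$, so the inequality of that lemma holds with $p$ in place of $\vec{A}(x)$, for every $S$.

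Take $L_S=L_i^+\cup L_i^-$. Then $\chi=0$ and $\lk(L_S,L\sm L_S)=0$, so $q_i^++q_i^-\leq0$. These $m$ quantities add up to zero, so they all vanish. We can therefore write $q_i^{\pm}=\pm\rho_i$. The parity of $\rho_i$ is given by \eqref{eq:parity} and \eqref{eq:lk}.

Now let $L_S$ consist of $L_i^+$ for $\ep_i=1$, and of $L_i^-$ for $\ep_i=-1$. This link is isotopic to $\Gamma^\ep$. By \eqref{eq:lk},
\[
\lk(L_S,L\sm L_S)=-\sum_i\ep_i^2Q_{ii}-2\sum_{i<j}\ep_i\ep_jQ_{ij}=-\ep^tQ\ep,
\]
and the inequality for this $S$ is \eqref{eq:bennequin}.
\end{proof}

\section{Main Theorem}

We now prove Theorem~\ref{thm:main}. We will associate a closed braid to each variable of $\varphi$, merge these into a framed link $\Gamma$, and obtain $K$ from the double of $\Gamma$ by further merges.

Fix a variable $x$. Take a set $P$ of strands, one for each clause containing the literal $x$, and a set $N$ of strands, one for each clause containing the literal $\neg x$. Take three more strands, called $v^+$, $v^-$ and $w$. Arrange them from top to bottom in the order $P,v^+,N,w,v^-$. Let $\beta_x$ be the pure braid given by the following five steps. All its crossings are negative, and the order within $P$ and within $N$ never changes.
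\[
\begin{array}{cll}
\text{Step}&\text{Move}&\text{Resulting order}\\ \hline
1&\text{each strand of $N$ descends across $w$ and $v^-$}&P,\ v^+,\ w,\ v^-,\ N\\
2&\text{each strand of $P$ descends across $v^+$ and $w$}&v^+,\ w,\ P,\ v^-,\ N\\
3&\text{$v^-$ descends across $N$}&v^+,\ w,\ P,\ N,\ v^-\\
4&\text{$w$ descends across $P$ and $N$}&v^+,\ P,\ N,\ w,\ v^-\\
5&\text{$v^+$ descends across $P$}&P,\ v^+,\ N,\ w,\ v^-
\end{array}
\]
Let $G_x$ be the closure of $\beta_x\Delta^{-2}$. Its components are unknots, which we call \emph{pieces}, and which we name after their strands. For a sublink of $G_x$ with any orientation, let $\fr$ be the sum of all the entries of its linking matrix, where each piece has framing $-1$.

\begin{lem}\label{lem:gadget}
Each of the following links, and its reverse, has a ribbon presentation with the stated value of $\chi+\fr$.
\begin{enumerate}
\item A single piece, or $v^+\cup-v^-$; here $\chi+\fr=0$.
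\item $c\cup-w$, for $c\in P\cup N$; here $\chi+\fr=2$.
\item $c\cup-v^+\cup v^-$ for $c\in P$, or $c\cup v^+\cup-v^-$ for $c\in N$; here $\chi+\fr=2$.
\end{enumerate}
\end{lem}

\begin{proof}
A single piece has $\chi=1$ and $\fr=-1$. The strands $v^+$ and $v^-$ do not cross in $\beta_x$, so $v^+\cup-v^-$ is a positive Hopf link. It bounds an annulus, so we may take $\chi=0$, and $\fr=-2+2=0$.

A strand $c\in P\cup N$ crosses $w$ exactly twice in $\beta_x$. Therefore $c\cup w$ is the closure of the $2$-braid $\sigma_1^{-4}$. Once $w$ is reversed, this link bounds an annulus and has linking number $2$. Hence $\chi=0$ and $\fr=-2+4=2$.

A strand $c\in P$ crosses $v^+$ twice in $\beta_x$, and $v^-$ stays below both of them. Therefore $c\cup v^+\cup v^-$ is the closure of the $3$-braid $\sigma_1^{-2}\Delta^{-2}$. The adjacent components $c$ and $-v^+$ bound an annulus which is disjoint from $v^-$. Cutting this annulus by one saddle leaves a disc, so the result is a two-component unlink. Hence we may take $\chi=1$. We have $\lk(c,-v^+)=2$, $\lk(c,v^-)=-1$ and $\lk(-v^+,v^-)=1$, so $\fr=-3+4=1$. The case $c\in N$ is the same with $v^+$ and $v^-$ interchanged, since $c$ crosses $v^-$ twice and $v^+$ stays above both of them.
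\end{proof}

Draw a front for $G_x$ as in Section 2. In Steps $1$, $2$ and $4$, let the descending strands pay. Enclose Steps $3$ and $5$ in two discs, called \emph{sites}, and fill these in according to a truth value for $x$.
\begin{itemize}
\item If $x$ is true, then the strands of $N$ pay in Step $3$, and $v^+$ pays in Step $5$.
\item If $x$ is false, then $v^-$ pays in Step $3$, and the strands of $P$ pay in Step $5$.
\end{itemize}
A descending strand that pays makes its zigzag even if it has nothing to cross. Thus $w$ has one zigzag, and $v^+$ and $v^-$ have one zigzag between them. The piece belonging to a clause has one zigzag if the corresponding literal is true, and two if it is false.

Place the fronts of all the links $G_x$ side by side, with the braids above some horizontal line and the lower branches below it. For each clause, choose one more site above the line, meeting only a short arc of one of its pieces; call it the \emph{spare site}. Working below the line, merge $v^+$ with $-v^-$ in each $G_x$, to form a component $V_x$. Similarly, for each clause, merge its three pieces to form a component $C$. Write $W_x$ for the piece $w$ of $G_x$. Let $\Gamma$ be the resulting link, and let $m$ be its number of components. Its smooth type does not depend on how the sites are filled.

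Give each component $\Gamma_i$ a \emph{budget} $B_i$, equal to $1$ for $V_x$ and $W_x$, and equal to $5$ for a clause component. Frame $\Gamma_i$ by the $\tb$ that it has when its pieces carry $B_i$ zigzags in total. In other words, $Q_{ii}$ is the value of $\fr$ on the pieces of $\Gamma_i$, plus the number of merges in $\Gamma_i$, minus $B_i$. This gives
\[
Q_{ii}=0\ \text{ for }V_x,\qquad Q_{ii}=-2\ \text{ for }W_x,\qquad Q_{ii}=-6\ \text{ for }C.
\]
If $x$ occurs in the clause $C$, then $\lk(V_x,C)=\pm1$. Hence no row of $Q$ vanishes.

To construct $K$, fill in the sites as if all the variables were true, and leave the spare sites without zigzags. Add a small vertical translate of this front, with the opposite orientation. On each $\Gamma_i$, choose one short interval below the line. Join the $2m$ components into a knot by $2m-1$ merges, which take place below the line and have all their feet next to these intervals. Finally, insert full twists between the two parallel strands in each spare site, so that the annulus along each $\Gamma_i$ has framing $Q_{ii}$. Let $K$ be the resulting smooth knot. It is obtained from the double $L$ of $\Gamma$ by $2m-1$ saddles along disjoint bands.

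Each merge can be drawn along a path with a bounded number of straight segments. Therefore the whole picture has polynomial size, and it can be constructed in polynomial time.

\begin{lem}\label{lem:sat}
If $\varphi$ is satisfiable, then $K$ has a front with $\tb=2m-1$ and $\rot=0$, whose number of crossings and cusps is bounded by a fixed polynomial in the length of $\varphi$.
\end{lem}

\begin{proof}
Fill in the sites of $\Gamma$ according to a satisfying assignment. Each $V_x$ and each $W_x$ then has one zigzag. A clause component has three zigzags, plus one for each false literal, and so it has at most five. Add zigzags in its spare site until it has exactly five. We now have a front $\Lambda$ for $\Gamma$ in which $\tb(\Gamma_i)=Q_{ii}$ for all $i$.

Let $\Lambda'$ be a small vertical translate of $\Lambda$. The front $\Lambda\cup-\Lambda'$ has $\rot=0$, and
\[
\tb(\Lambda\cup-\Lambda')=\tb(\Lambda)+\tb(\Lambda')-2\lk(\Lambda,\Lambda')=0.
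\]
Perform the same $2m-1$ merges as in the construction of $K$. We get the front of a knot $K'$, of polynomial size, with $\tb=2m-1$ and $\rot=0$.

The diagrams of $K$ and $K'$ agree outside the sites. Inside each site, they are doubles of tangles which are isotopic relative to their endpoints. So, after an isotopy, they differ only by full twists in the annuli. The total number of these twists along each $\Gamma_i$ is zero, since both annuli have framing $Q_{ii}$. All the bands attached to that annulus have their feet next to one interval, so we can slide the twists along the complementary arc and cancel them. Hence $K'$ is isotopic to $K$.
\end{proof}

\begin{lem}\label{lem:unsat}
If there are integers $\rho_i$ as in Theorem~\ref{thm:rotation} for the framed link $\Gamma$, then $\varphi$ is satisfiable.
\end{lem}

\begin{proof}
Given $\ep$, let $G_x^\ep$ be the oriented sublink of $G_x$ formed by the pieces that belong to $\Gamma^\ep$. The link $\Gamma^\ep$ is obtained from the split union of the links $G_x^\ep$ by some number $b$ of merges. Merges add up the linking numbers between different components, so the definition of the framings gives
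\[
\ep^tQ\ep=\sum_x\fr(G_x^\ep)+b-\sum_{\ep_i\neq0}B_i.
\]
Ribbon presentations of the non-empty links $G_x^\ep$, with Euler characteristics $\chi_x$, combine to give one for $\Gamma^\ep$, with Euler characteristic $\sum_x\chi_x-b$. Therefore \eqref{eq:bennequin} becomes
\begin{equation}\label{eq:budget}
\sum_{\ep_i\neq0}(B_i-\ep_i\rho_i)\geq\sum_x\big(\chi_x+\fr(G_x^\ep)\big).
\end{equation}

First take $\Gamma^\ep$ to be $\pm V_x$ or $\pm W_x$. By Lemma~\ref{lem:gadget}(1), we get $|\rho(V_x)|\leq1$ and $|\rho(W_x)|\leq1$. Both numbers are odd, because the framings are even. Hence both are $\pm1$. Declare $x$ to be true if $\rho(V_x)=\rho(W_x)$, and false otherwise.

Fix a clause $C$. For each of its three variables $x$, put $\eta_x=1$ if the literal in $C$ is $x$, and $\eta_x=-1$ if it is $\neg x$. The set
\[
R_x=\{\eta_x\rho(V_x),\ \rho(W_x)\}\subseteq\{1,-1\}
\]
has one element if that literal is true, and two elements if it is false.

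For $s=\pm1$, let $k_s$ be the number of variables $x$ of $C$ with $s\in R_x$. Define $\ep$ as follows. Put $\ep(C)=-s$. For each of these $k_s$ variables, put $\ep(W_x)=s$ if $\rho(W_x)=s$, and put $\ep(V_x)=\eta_xs$ if not; in the second case, $\eta_x\rho(V_x)=s$. Let all the other entries of $\ep$ be zero.

Each selected component $V_x$ or $W_x$ has $B_i=1$ and $\ep_i\rho_i=1$, so it contributes nothing to the left side of \eqref{eq:budget}. For each of the $k_s$ variables, $G_x^\ep$ is one of the links in parts (2) and (3) of Lemma~\ref{lem:gadget}, up to reversal. For every other variable, $G_x^\ep$ is a single piece or is empty. Thus \eqref{eq:budget} reads
\[
5+s\rho(C)\geq2k_s.
\]
Adding the inequalities for $s=1$ and $s=-1$ gives $k_1+k_{-1}\leq5$. However, $k_1+k_{-1}=\sum_x|R_x|$ is three plus the number of false literals in $C$. So at least one literal of $C$ is true.
\end{proof}

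\begin{proof}[Proof of Theorem \ref{thm:main}]
We have already constructed $m$ and $K$. Let $n$ be $\kappa$ times the polynomial bound of Lemma~\ref{lem:sat}, rounded up to an integer, and let $T=T(n,n^2+1)$. All of these are computed in polynomial time, without knowing an assignment.

By Lemma~\ref{lem:sarkar}(2) and Theorem~\ref{thm:rotation}, the double of $\Gamma$ has a diagram $\mf{L}$ with
\[
\tau(K)\leq\tau_{\mf{L}}+\frac{2m-1}{2}\leq m.
\]
If $\varphi$ is satisfiable, then Lemmas~\ref{lem:sat} and~\ref{lem:torus} provide the required cobordism, and show that $\tau(K)=m$. Conversely, if $\tau(K)=m$, then $\tau_{\mf{L}}=\frac12$. Theorem~\ref{thm:rotation} then provides the integers $\rho_i$, and $\varphi$ is satisfiable by Lemma~\ref{lem:unsat}. Since $\tau(K)$ is an integer, it is at most $m-1$ whenever $\varphi$ is not satisfiable.
\end{proof}

\section{Applications}

In this section, knots are given by diagrams, and $m$, $K$ and $T$ denote the output of Theorem~\ref{thm:main} for a formula $\varphi$. Hardness of decision problems refers to polynomial-time many-one reductions.

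\begin{thm}\label{thm:tau}
Deciding whether a knot has $\tau=0$ is both $\NP$-hard and $\coNP$-hard. This remains true for knots of Seifert genus at most one with trivial Alexander polynomial.
\end{thm}

\begin{proof}
Let $K_1=T(2,2m+1)\#\overline{K}$ and $K_2=K\#\overline{T(2,2m-1)}$. Then $\tau(K_1)=m-\tau(K)$ is positive exactly when $\varphi$ is not satisfiable, and $\tau(K_2)=\tau(K)-m+1$ is positive exactly when $\varphi$ is satisfiable.

Let $D(K_i)$ be the untwisted positive Whitehead double of $K_i$. It has genus at most one and trivial Alexander polynomial, and a diagram for it can be drawn in polynomial time. By \cite{Hed}, $\tau(D(K_i))$ is $1$ if $\tau(K_i)>0$, and is $0$ otherwise. Hence $\tau(D(K_1))=0$ if and only if $\varphi$ is satisfiable, and $\tau(D(K_2))=0$ if and only if it is not.
\end{proof}

In particular, unless $\NP=\coNP$, neither the vanishing nor the non-vanishing of $\tau$ can always be certified in polynomial time. In this respect $\tau$ differs from the Seifert genus, although knot Floer homology determines both.

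\begin{thm}\label{thm:genus}
Given a knot in $S^3$ and an integer $k$, deciding whether the smooth four-ball genus of the knot is at most $k$ is $\NP$-hard.
\end{thm}

\begin{proof}
Let $K_0=T\#\overline{K}$ and $k=g(T)-m$. If $\varphi$ is satisfiable, then the cobordism from $K$ to $T$ gives a surface of genus $k$ in the four-ball with boundary $K_0$. Otherwise,
\[
g^*(K_0)\geq\tau(K_0)=g(T)-\tau(K)\geq k+1.\qedhere
\]
\end{proof}

For a diagram with $c$ crossings, both $|\tau|$ and $g^*$ are at most $\frac{c}{2}$. Our last theorem says that the exponent in this trivial estimate cannot be improved by any efficient approximation.

\begin{thm}\label{thm:approx}
Fix $\delta>0$. Unless $\mathrm{P}=\NP$, no polynomial-time algorithm computes $\tau$, or computes $g^*$, to within an additive error of $c^{1-\delta}$ on all knot diagrams with $c$ crossings.
\end{thm}

\begin{proof}
Let $K_0$ and $k$ be as in the previous proof, and let $c_0$ be the number of crossings in our diagram of $K_0$. Take the connected sum of $r$ copies of $K_0$, where $r$ is the least integer with $r^\delta>2c_0$. It has a diagram with $c=rc_0$ crossings. This number is polynomial in the length of $\varphi$, and $2c^{1-\delta}<r$.

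The invariant $\tau$ is additive, $g^*$ is subadditive, and $\tau\leq g^*$. Therefore, both invariants of the connected sum are at most $rk$ if $\varphi$ is satisfiable, and both are at least $rk+r$ if it is not. An approximation to either one with error at most $c^{1-\delta}$ would distinguish these two cases.
\end{proof}

The integer $k$ in Theorem~\ref{thm:genus} is part of the input. Our argument does not decide whether sliceness, which is the case $k=0$, is $\NP$-hard.

\end{document}
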